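\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{thm-restate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\rect}{\mathrm{rect}}
\newcommand{\gavg}{\gamma_2^{\mathrm{avg}}}
\newcommand{\braket}[2]{\langle#1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Explicit matrices with polynomial sign rank\\ and constant average margin}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lee and Shraibman proved that a semidefinite program determines the logarithm of approximation rank up to small factors, and asked whether sign rank can also be approximated efficiently. The natural candidate is the average margin, the semidefinite quantity behind Forster's method. Hatami, Hatami, Pires, Tao, and Zhao showed by counting that this method can give a constant bound on an $n$-by-$n$ matrix of sign rank nearly $n^{1/3}$. Their argument yields neither a specific matrix nor a way to certify its sign rank.

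We give a lower bound technique which works on such matrices. For every $\epsilon>0$ we construct, in deterministic polynomial time, $n$-by-$n$ matrices of sign rank at least $n^{1/2-\epsilon}$, and matrices with $n$ columns and polynomially many rows of sign rank at least $n^{1-\epsilon}$. On these matrices and all their submatrices, the average margin, VC dimension, and monochromatic rectangle methods give only constant bounds. The second example is nearly the largest gap possible, as sign rank is at most $n$. We also improve the non-explicit gap for square matrices to $n^{1-\epsilon}$.
\end{abstract}

\section{Introduction}
An approximation algorithm for a minimization problem must in particular recognize instances whose optimum is large. Before looking for such an algorithm, it therefore makes sense to ask which large optima the available lower bound methods can recognize, and what to do about the others.

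We study this question for {\em sign rank}. The sign rank $\rk_\infty(A)$ of a sign matrix $A$ is the least rank of a real matrix $B$ with $A[i,j]B[i,j]>0$ for all $i,j$. By a theorem of Paturi and Simon \cite{PS86}, its logarithm is the unbounded-error communication complexity of $A$, up to an additive constant. If the entries of $B$ must also have magnitude in $[1,\alpha]$, one obtains the approximation rank $\rk_\alpha(A)$. For fixed $1<\alpha<\infty$, Lee and Shraibman \cite{LS09} showed that this is polynomially related to the semidefinite quantity $\gamma_2^\alpha(A)$, up to factors logarithmic in the size of $A$. They left open the approximation of sign rank. The limiting quantity $\gamma_2^\infty$, the inverse of the best margin of $A$, does not serve, because it can be exponentially larger than sign rank \cite{BVW07,She08}.

Forster's theorem \cite{For02} suggests a repair. A low rank matrix may have very small entries, but after its rows and columns are rescaled, its entries are large on average. Replacing the worst-case margin by the average margin under a product distribution thus gives a valid lower bound on sign rank. We denote it by $\gavg$. Forster's spectral bound and refinements such as that of Razborov and Sherstov \cite{RS10} work by bounding the average margin. To our knowledge, this is the source of all previously published polynomial lower bounds for explicit matrices; see the recent account of Bun and Juvekar \cite{BJ26}.

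The other classical methods are the VC dimension \cite{PS86} and the size of monochromatic rectangles \cite{APPRS05}, and neither can exceed logarithmic bounds. Write $\rect(A)$ for the largest $c$ such that, under every product distribution, $A$ has a monochromatic rectangle of measure at least $c$. Hatami, Hatami, Pires, Tao, and Zhao \cite{HHPTZ22} showed that when $\rect(A)$ is bounded away from zero, all three methods give a constant. By counting the subsets of a set of point-line incidences, they proved that some $n$-by-$n$ matrices with this property have sign rank $\Omega(n^{1/3}/\log n)$, and they asked for explicit examples of unbounded sign rank. We give explicit examples of polynomial sign rank.

\begin{restatable}{theorem}{mainthm}\label{main}
For every $0<\epsilon<1/2$ there is a constant $C$ such that, for every sufficiently large power of two $n$, the following sign matrices exist.
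\begin{enumerate}
\item An $n$-by-$n$ matrix of sign rank at least $n^{1/2-\epsilon}$, constructible deterministically in time $n^C$.
\item A matrix with $n$ columns and at most $n^C$ rows, of sign rank at least $n^{1-\epsilon}$, constructible deterministically in time $n^C$.
\item An $n$-by-$n$ matrix of sign rank at least $n^{1-\epsilon}$.
\end{enumerate}
Each of these matrices $A$ satisfies $\rect(A)\ge 1/C$ and $\gavg(A)\le C$, has VC dimension at most $C$, and has no $C$-by-$C$ submatrix all of whose entries are $-1$.
\end{restatable}

The first item comes within a factor $n^\epsilon$ of Forster's bound for Hadamard matrices. The other two determine how well the average margin approximates sign rank. A matrix with $n$ columns has $1\le \gavg(A)\le\rk_\infty(A)\le n$, and so we obtain the following.

\begin{corollary}
The largest value of $\rk_\infty(A)/\gavg(A)$ over $n$-by-$n$ sign matrices is $n^{1-o(1)}$. For every $\epsilon>0$, a ratio of $n^{1-\epsilon}$ is attained by explicit matrices with $n$ columns and polynomially many rows.
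\end{corollary}

We do not settle the question of Lee and Shraibman: we give neither an approximation algorithm nor a hardness result. The theorem shows that the direct analogue of their algorithm fails about as badly as it could, and its proof supplies a checkable certificate of large sign rank on matrices where that analogue fails.

Here is the idea of the proof. Forster's method sees only the largest entries of a realization $B$. If $A$ has many large monochromatic rectangles, then $B$ can be enormous on those rectangles and hide the rest of the matrix. To uncover the rest, we multiply $B$ entrywise by a fixed matrix $E$, a {\em mask}, which vanishes on all the rectangles. This removes the large entries exactly, whatever their size, and multiplies the rank by at most $\rk(E)$. We then place a hard sign pattern on the support of $E$ and apply a version of Forster's theorem which tolerates zeros.

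The mask must have low rank, yet its support must contain no large rectangle, since the hard pattern would be visible there. Alon and Szegedy \cite{AS99} obtained low rank matrices of this kind in their work on nearly orthogonal vectors, by sampling from a tensor power of the Frankl--R\"odl configuration \cite{FR87}; see Balla \cite{Bal24} for a bipartite version. We derandomize their construction and strengthen its conclusion to cover all product distributions. The use of an entrywise product to cancel uncontrolled entries goes back at least to Haemers \cite{Hae79}.

Counting arguments have long given matrices of sign rank $n^{1-\epsilon}$ with constant VC dimension \cite{BES02}; see also \cite{AMY16}. Those arguments do not provide the large monochromatic rectangles which defeat Forster's method.

\section{Preliminaries}
We use two known results without proof. The first is a special case of the forbidden intersection theorem of Frankl and R\"odl.

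\begin{lemma}[\cite{FR87}]\label{FR}
There is a constant $0<c<4$ with the following property. Let $d$ be a sufficiently large multiple of $4$, and let $\mathcal F,\mathcal G$ be families of subsets of $\{1,\ldots,d\}$ with $|F\cap G|\ne d/4$ for all $F\in\mathcal F$ and $G\in\mathcal G$. Then $|\mathcal F||\mathcal G|\le(4-c)^d$.
\end{lemma}

The second is needed only for the third item of Theorem~\ref{main}.

\begin{lemma}[see \cite{AMY16}]\label{count}
For $r\ge1$, the number of $n$-by-$n$ sign matrices of sign rank at most $r$ is $2^{O(rn\log n)}$.
\end{lemma}

\subsection{Matrix notation}
All matrices are real and logarithms are base two. We write $\|u\|$ for the Euclidean norm of a vector, and $\|A\|$ and $\|A\|_{tr}$ for the spectral and trace norms of a matrix. The entrywise product is $A\circ B$; it satisfies $\rk(A\circ B)\le\rk(A)\rk(B)$. The notation $A\ge0$ means that every entry is nonnegative. The norm $\gamma_2(B)$ is the minimum of $\max_{i,j}\|u_i\|\|v_j\|$ over all representations $B[i,j]=\braket{u_i}{v_j}$.

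The following definition expresses the inverse average margin of \cite{HHPTZ22} in terms of $\gamma_2$.

\begin{definition}
For a sign matrix $A$, let
\[
\gavg(A)=\sup_{\mu,\nu}\ \min\Bigl\{\gamma_2(B): A\circ B\ge0,\ \sum_{i,j}\mu(i)\nu(j)A[i,j]B[i,j]=1\Bigr\},
\]
where $\mu$ and $\nu$ are probability distributions on the rows and columns.
\end{definition}

For fixed $\mu,\nu$ the minimum is a semidefinite program. Forster's argument gives $\gavg(A)\le\rk_\infty(A)$ \cite{For02,HHPTZ22}. The next proposition shows that $\gavg$ dominates the spectral bound on every submatrix, and that monochromatic rectangles keep it small.

\begin{proposition}[cf. \cite{HHPTZ22}]\label{avg}
If $A'$ is an $a$-by-$b$ submatrix of a sign matrix $A$, then
\[
\frac{\sqrt{ab}}{\|A'\|}\le\gavg(A)\le\frac1{\rect(A)}.
\]
\end{proposition}

\begin{proof}
For the first inequality take $\mu,\nu$ uniform on the rows and columns of $A'$. If $B$ is feasible and $B'$ is the corresponding submatrix, then $ab=\braket{A'}{B'}\le\|A'\|\|B'\|_{tr}\le\|A'\|\sqrt{ab}\,\gamma_2(B)$. For the second, let $B$ be the indicator of a monochromatic rectangle, multiplied by its sign and divided by its measure.
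\end{proof}

We also need Forster's isotropic position. Our matrices have zeros which must be preserved, so we cannot perturb them into general position. The standard remedy is to pass to a densest subspace \cite{Bar98,DSW14}. We include a proof.

\begin{lemma}\label{position}
Let $c_1,\ldots,c_n$ be nonzero vectors spanning a space of dimension at most $R$. There are a subspace $U$ of dimension $1\le p\le R$ and an isomorphism $T:U\to\R^p$ with the following property. If $S=\{j:c_j\in U\}$ and $w_j=Tc_j/\|Tc_j\|$, then
\[
\sum_{j\in S}w_jw_j^T=\lambda I,\qquad\text{where }\lambda=\frac{|S|}p\ge\frac nR .
\]
\end{lemma}

\begin{proof}
Among the nonzero subspaces of the span, choose $U$ to maximize $\lambda=|S|/\dim U$, and subject to this to have least dimension. Then $\lambda\ge n/R$. Identify $U$ with $\R^p$ and scale the $c_j$, $j\in S$, to unit length. The case $p=1$ is immediate, so assume $p\ge2$.

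For $1\le l<p$, a subspace of dimension $p-l$ contains fewer than $\lambda(p-l)$ of these vectors. As $p\lambda$ is an integer, at least $\lambda l+1/p$ lie outside it. By compactness there is $0<\theta\le1$ such that, for every orthonormal basis $b_1,\ldots,b_p$ and every $1\le l<p$, at least $\lambda l+1/p$ of the vectors have a projection of norm at least $\theta$ onto the span of $b_1,\ldots,b_l$.

Consider $F(Q)=\sum_{j\in S}\log(c_j^TQc_j)$ on positive definite matrices of determinant one. Let $Q$ have eigenvalues $2^{a_1}\ge\cdots\ge2^{a_p}$ with eigenvectors $b_1,\ldots,b_p$, and let $l(j)$ be the least $l$ for which the above projection of $c_j$ has norm at least $\theta$. Then $c_j^TQc_j\ge\theta^2 2^{a_{l(j)}}$. Summing by parts and using $\sum_l a_l=0$,
\[
\sum_{j\in S}a_{l(j)}\ge\lambda p\,a_p+\sum_{l<p}\Bigl(\lambda l+\frac1p\Bigr)(a_l-a_{l+1})=\frac{a_1-a_p}p .
\]
Thus $F$ has compact sublevel sets and attains its minimum. At a minimizer, $\sum_j c_jc_j^T/(c_j^TQc_j)$ is a multiple of $Q^{-1}$. With $T=Q^{1/2}$, the matrix $\sum_j w_jw_j^T$ is then a multiple of $I$, and its trace is $|S|$.
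\end{proof}

\section{Main Result}
The proof has two parts. We first construct a low rank mask whose zeros account for a large rectangle under every product distribution without a heavy atom. We then bound from below the rank of any matrix which agrees with a hard sign pattern on its support, provided that the support is not too small.

\subsection{Constructing the mask}

\begin{theorem}\label{mask}
For every $0<\eta\le1$ there is an integer $t$ such that, for all sufficiently large $N$, one can construct in deterministic time polynomial in $N$ an $N$-by-$N$ matrix $E\ge0$ with the following properties.
\begin{enumerate}
\item[(i)] $\rk(E)\le N^\eta$.
\item[(ii)] At least $N/2$ columns of $E$ have at least $N^{1-\eta}/2$ nonzero entries each.
\item[(iii)] Every $t$-by-$t$ submatrix of $E$ contains a zero.
\item[(iv)] For all distributions $\mu,\nu$ on the rows and columns, either $E$ vanishes on a rectangle of $(\mu\times\nu)$-measure at least $1/t$, or one of $\mu,\nu$ gives a single index probability at least $1/t$.
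\end{enumerate}
\end{theorem}

\begin{proof}
{\em The alphabet.} Let $d$ be a large multiple of $4$, and let $\Sigma$ be the set of vectors in $\{-1,+1\}^d$ with coordinate sum zero. Then $|\Sigma|\ge2^d/(d+1)$. Two such vectors are orthogonal exactly when their sets of positive coordinates meet in $d/4$ places. Let
\[
\delta=(d+1)(1-c/4)^{d/2},
\]
and call a subset of $\Sigma$ {\em small} if it has at most $\delta|\Sigma|$ elements. By Lemma~\ref{FR}, if no vector of $S\subseteq\Sigma$ is orthogonal to a vector of $S'\subseteq\Sigma$, then $S$ or $S'$ is small.

As $\delta$ decays exponentially, we can fix $d$, depending only on $\eta$, so that $2\delta^{1/4}\le d^{-8/\eta}$. Set $k=\lfloor\eta\log N/(2\log d)\rfloor$. For large $N$ we have $k\ge\eta\log N/(4\log d)$, and hence
\begin{equation}\label{params}
d^{2k}\le N^\eta,\qquad(2\delta^{1/4})^k\le N^{-2}.
\end{equation}

{\em The words.} Call a subset of $\Sigma^k$ {\em thin} if it has the form
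\[
W=\{x:x(l)\in S_l\text{ for at least $k/4$ values of }l\}
\]
for some small, possibly empty, sets $S_1,\ldots,S_k$. By a union bound and (\ref{params}), a uniformly random word lies in a given thin set with probability at most $2^k\delta^{k/4}\le N^{-2}$. There are at most $2^{|\Sigma|k}\le N^{|\Sigma|}$ thin sets.

We choose words $x_1,\ldots,x_N$ in turn, allowing repetitions, each to minimize
\[
\Phi_i=\sum_{W\text{ thin}}N^{|\{j\le i\,:\,x_j\in W\}|}.
\]
For a uniformly random $x_i$ the expectation of $\Phi_i$ is at most $(1+1/N)\Phi_{i-1}$, so the minimizer satisfies the same bound. Therefore $\Phi_N\le3N^{|\Sigma|}$. For $N>3$ this means that
\begin{equation}\label{few}
\text{every thin set contains $x_j$ for at most $|\Sigma|$ indices $j$.}
\end{equation}
There are polynomially many words and thin sets, so the procedure takes polynomial time. Now define
\[
E[i,j]=\prod_{l=1}^k\braket{x_i(l)}{x_j(l)}^2,\qquad t=64|\Sigma|^2 .
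\]

{\em Properties (i) and (ii).} The matrix $E$ is the Gram matrix of the vectors $\bigotimes_l x_i(l)^{\otimes2}$, which lie in dimension $d^{2k}\le N^\eta$. This gives (i). It also shows that $E$ is symmetric with positive diagonal. Suppose that more than $N/2$ columns have fewer than $N^{1-\eta}/2$ nonzero entries. Repeatedly select one of the remaining such indices $j$ and discard every $i$ with $E[i,j]\ne0$. This selects more than $N^\eta$ indices, and they form a nonsingular diagonal submatrix, contradicting (i).

{\em Property (iii).} Suppose that $E$ has no zero on $I\times J$. Let $S_l=\{x_i(l):i\in I\}$ and $S'_l=\{x_j(l):j\in J\}$. There is no orthogonal pair between $S_l$ and $S'_l$, so one of them is small. By symmetry, assume that $S_l$ is small for at least $k/2$ values of $l$. Replacing the other $S_l$ by the empty set defines a thin set containing every $x_i$ with $i\in I$. By (\ref{few}), $|I|\le|\Sigma|<t$.

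{\em Property (iv).} Let $S_l$ be the set of symbols which $x_i(l)$ takes with probability at least $1/(8|\Sigma|)$ when $i$ is drawn from $\mu$. Define $S'_l$ likewise from $\nu$. If some $a\in S_l$ and $b\in S'_l$ are orthogonal, then $E$ vanishes on $\{i:x_i(l)=a\}\times\{j:x_j(l)=b\}$, which has measure at least $1/t$.

Otherwise, we may again assume that $S_l$ is small for at least $k/2$ values of $l$. Let $W$ be the thin set these define. Under $\mu$, the expected number of $l$ with $x_i(l)\notin S_l$ is at most $k/8$. With probability at least $1/2$ this number is at most $k/4$, in which case $x_i\in W$. By (\ref{few}), some index has probability at least $1/(2|\Sigma|)\ge1/t$.
\end{proof}

Call a sign matrix a {\em filling} of $E$ if it equals $+1$ wherever $E$ is zero. The classical methods fail on every filling, whatever its signs on the support of $E$.

\begin{corollary}\label{filling}
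Let $A$ be a submatrix of a filling of $E$. Then $\rect(A)\ge1/(2t)$ and $\gavg(A)\le2t$. Moreover, $A$ has no $t$-by-$t$ submatrix of $-1$'s, and its VC dimension is less than $2t$.
\end{corollary}

\begin{proof}
Given a product distribution on $A$, extend it by zero and apply (iv). A rectangle on which $E$ vanishes is monochromatic in $A$. If instead a single row or column has probability at least $1/t$, its more likely sign gives a monochromatic rectangle of measure at least $1/(2t)$. Proposition~\ref{avg} now bounds $\gavg(A)$.

Every $-1$ lies in the support of $E$, so the next claim follows from (iii). Finally, if $2t$ columns were shattered, then $t$ of them would all equal $-1$ in at least $2^t\ge t$ rows.
\end{proof}

\subsection{Lower bounds in the presence of zeros}
We next show that a matrix which never disagrees in sign with a hard pattern has large rank, even if most of its entries are zero. The first part of the lemma follows Forster's argument. The second uses higher moments, which gives a nearly linear bound when there are enough rows.

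\begin{lemma}\label{weak}
Let $H$ be an $N$-by-$n$ sign matrix, and let $M$ be a real matrix of rank at most $R$ with $H\circ M\ge0$. Suppose that every column of $M$ has at least $\beta N$ nonzero entries, where $\beta>0$.
\begin{enumerate}
\item[(a)] $R\ge\sqrt{\beta Nn}/\|H\|$.
\item[(b)] If the entries of a uniformly random row of $H$ are unbiased and $2q$-wise independent, then
\[
R\ge\frac n{2q}\Bigl(\frac\beta n\Bigr)^{1/q}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{position} to the columns $c_j$ of $M$. The $i$th coordinate is a linear functional on $U$, so there is a vector $u_i\in\R^p$ with $\braket{u_i}{w_j}=M[i,j]/\|Tc_j\|$ for all $j\in S$. Call row $i$ {\em active} if $u_i\ne0$. Since $S$ is nonempty, at least $\beta N$ rows are active. Let $z_i=\sum_{j\in S}H[i,j]w_j$. The hypothesis $H\circ M\ge0$ gives
\begin{equation}\label{agree}
\braket{u_i}{z_i}=\sum_{j\in S}|\braket{u_i}{w_j}|.
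\end{equation}

For (a), let $i$ be active. As $|\braket{u_i}{w_j}|\le\|u_i\|$, the right side of (\ref{agree}) is at least $\sum_j\braket{u_i}{w_j}^2/\|u_i\|=\lambda\|u_i\|$. Hence $\|z_i\|\ge\lambda$, and
\[
\beta N\lambda^2\le\sum_i\|z_i\|^2\le\|H\|^2\sum_{j\in S}\|w_j\|^2=\|H\|^2\lambda p .
\]
Dividing by $\lambda$ and using $\lambda\ge n/R$ and $p\le R$ proves (a).

For (b), substitute $u_i=\lambda^{-1}\sum_j\braket{u_i}{w_j}w_j$ in the left side of (\ref{agree}) to get
\[
\sum_{j\in S}|\braket{u_i}{w_j}|=\frac1\lambda\sum_{j\in S}\braket{u_i}{w_j}\braket{w_j}{z_i}.
\]
For an active row this sum is positive, so $|\braket{w_j}{z_i}|\ge\lambda$ for some $j\in S$.

Now fix $j$ and let $i$ be uniformly random. The variable $\braket{w_j}{z_i}=\sum_{l\in S}H[i,l]\braket{w_j}{w_l}$ is a combination of $2q$-wise independent signs whose squared coefficients sum to $\lambda$. Its $2q$th moment is the same as for fully independent signs, and so is at most $(2q\lambda)^q$ by Khintchine's inequality. By Markov's inequality, its absolute value reaches $\lambda$ with probability at most $(2q/\lambda)^q$. A union bound over $j$ gives
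\[
\beta\le n(2q/\lambda)^q\le n(2qR/n)^q,
\]
which is (b).
\end{proof}

\subsection{Putting everything together}
It remains to fill the mask with a hard pattern.

\mainthm*

\begin{proof}
Each of the three matrices will be a submatrix of a filling of a mask $E$ from Theorem~\ref{mask}, with $\eta$ depending only on $\epsilon$. The last sentence of the theorem then follows from Corollary~\ref{filling}. Write $m=N^\eta$, and call a column {\em heavy} if $E$ has at least $N/(2m)$ nonzero entries in it. At least half of the columns are heavy.

{\em First item.} Take $N=n$ and $\eta=\epsilon/2$, and let $H$ be the $n$-by-$n$ Sylvester--Hadamard matrix. Define
\begin{equation}\label{defA}
A[i,j]=\begin{cases}H[i,j]&\text{if }E[i,j]\ne0,\\+1&\text{otherwise.}\end{cases}
\end{equation}
Let $B$ have the sign pattern of $A$ and rank $r=\rk_\infty(A)$. The matrix $M=E\circ B$ has rank at most $mr$, has the same support as $E$, and satisfies $H\circ M\ge0$. Apply Lemma~\ref{weak}(a) to the heavy columns, with $\beta=1/(2m)$. Every submatrix of $H$ has norm at most $\sqrt n$, so $mr\ge\sqrt{n/(4m)}$. Thus, for large $n$,
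\[
r\ge\tfrac12n^{1/2-3\epsilon/4}\ge n^{1/2-\epsilon}.
\]

{\em Second item.} Take $q=\lceil2/\epsilon\rceil$, $N=n^{2q}$, and $\eta=\epsilon/(16q)$, so that $m=n^{\epsilon/8}$. Keep $n$ heavy columns of $E$ and identify them with the elements of the field $\mathbb F_n$. Identify the $N$ rows with the polynomials $f$ of degree less than $2q$ over this field, and let $H[f,j]=(-1)^{\mathrm{tr}(f(j))}$, where $\mathrm{tr}$ is the trace to $\mathbb F_2$. The entries of a random row of $H$ are unbiased and $2q$-wise independent.

Define the $N$-by-$n$ matrix $A$ by (\ref{defA}), and define $r$ and $M$ as before. Lemma~\ref{weak}(b) gives
\[
mr\ge\frac n{2q}\Bigl(\frac1{2mn}\Bigr)^{1/q}\ge\frac{n^{1-\epsilon/2}}{4qm}.
\]
Hence $r\ge n^{1-3\epsilon/4}/(4q)\ge n^{1-\epsilon}$ for large $n$. Both constructions so far take time polynomial in $n$.

{\em Third item.} Take $N=n$ and $\eta=\epsilon/2$. The mask has at least $n^2/(4m)$ nonzero entries, and so at least $2^{n^2/(4m)}$ fillings. By Lemma~\ref{count}, one of them has sign rank $\Omega(n/(m\log n))$, which is at least $n^{1-\epsilon}$ for large $n$.
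\end{proof}

\section{Discussion and open problems}
For approximation rank, the entries of a realization have comparable sizes and a norm can account for all of them at once. For sign rank, the entries responsible for the lower bound may be arbitrarily small compared with the rest, and our examples show that passing to submatrices does not expose them. Passing to a submatrix is the same as applying a mask of rank one. Masks of higher rank are therefore a strictly stronger tool: on our square examples they raise the bound from a constant to $n^{1/2-\epsilon}$.

The resulting certificate consists of the matrices $E$ and $H$, and can be checked in polynomial time. We do not know how to find a good mask for a given matrix, or whether every matrix of polynomial sign rank has one. In particular, the problem of Lee and Shraibman remains open in the form closest to their theorem: can $\log\rk_\infty(A)$ be approximated within a constant factor in polynomial time?

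Two narrower questions also remain. One is to make the third item of Theorem~\ref{main} explicit. The other is to make the method tolerate errors. A mask removes only the entries on which it vanishes, so it says little when an arbitrary small fraction of the signs of a realization may be wrong.

\end{document}
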